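# Chaotic components of typical conservative diffeomorphisms and Pesin's decomposition regained

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1977 Ya. Pesin proved that the set where all Lyapunov exponents of a smooth volume preserving diffeomorphism are nonzero splits into countably many ergodic components of positive volume. A single zero exponent can destroy this conclusion. We prove that for a typical diffeomorphism one nonzero exponent is enough. Namely, we construct a $C^\infty$-small random diffeomorphism $\varphi$ with the following property. For every volume preserving $C^2$ diffeomorphism $f$ of a closed manifold, almost surely the set where $\varphi\circ f$ has a positive exponent splits into at most countably many ergodic components of positive volume, each of them Kolmogorov up to a finite period. No partial hyperbolicity or domination is assumed, the dimension is arbitrary, and the same holds for symplectic maps. The proof shows that stable discs and long pieces of unstable manifolds are almost uncorrelated at all small scales.

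## 1 Introduction

### 1.1 Neutral directions and ergodic components

Let $A$ be an Anosov automorphism of a torus. Every orbit of the skew product $A\times\mathrm{id}$ has a positive Lyapunov exponent, and yet each ergodic component is a horizontal slice of volume zero. After a perturbation the neutral direction becomes hard to control, since the center foliation need not be absolutely continuous. Ilyashenko and Negut [IN] showed that Hölder estimates can sometimes stand in for the Fubini theorem, and so carried measure-theoretic statements from skew products over to their perturbations.

The example raises a question that makes sense for any conservative system. *Can the chaotic orbits of a typical system be confined to invariant sets of volume zero?* In Hamiltonian mechanics, the expectation that they cannot goes back at least to Froeschlé [F].

Three kinds of answers are known. Pesin [P] excluded such confinement when no exponent vanishes. Avila, Crovisier and Wilkinson [ACW] proved that a $C^1$-generic volume preserving diffeomorphism with positive metric entropy is ergodic and nonuniformly hyperbolic. Their perturbation methods are specific to the $C^1$ topology, and in high regularity KAM tori rule out generic ergodicity [CS]. Finally, in the $C^r$ topology, $r\ge2$, zero exponents have been handled within the program of Pugh and Shub [PS]; see [BW], [RRU], [LZ], [C]. To our knowledge, the results of this last kind all assume partial hyperbolicity.

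In this paper we answer the question for arbitrary conservative diffeomorphisms, in every regularity from $C^2$ to $C^\infty$.

Several ideas are borrowed. Proving absolute continuity by a second moment over parameters is the transversality method; see [PeS]. Tsujii [T] used it, together with random perturbations, for partially hyperbolic surface endomorphisms. Kaloshin and Hunt [KH] perturbed arbitrary diffeomorphisms along weakly recurrent orbits. Equidistribution of unstable discs at exponentially small scales is central in [DKR], where it is derived from exponential mixing. The difficulty here is that no rate of mixing, or of return to a Pes in block, is available.

The rest of Section 1 contains the statements. The perturbation is built in Section 2, and Section 3 describes unstable discs. Section 4 contains the main estimate, from which the theorems are deduced in Section 5. Two technical lemmas are proved in the Appendix.

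### 1.2 Pesin's decomposition for typical maps

Let $M$ be a closed Riemannian manifold of dimension $d\geq2$ with a sm ooth positive probability measure $m$. Denote by $\mathrm{Diff}^r_m(M)$ the group of $C^r$ diffeomorphisms preserving $m$. The *chaotic set* of $g\in \mathrm{Diff}^2_m(M)$ is
$$\Lambda(g)=\Big\{x:\ \lim_{n\to\infty}\tfrac1n\log\|Dg^n(x)\|>0\Big\}.$$
Almost everywhere outside $\Lambda(g)$ all exponents vanish, so $g$ has zero entropy there.

**Definition 1.** The map $g$ *has a Pesin decomposition* if $\Lambda(g)$ is, mod $0$, the disjoint union of at most countably many sets $\Lambda_i$ of positive measure such that:

- $g$ permutes the sets $\Lambda_i$ in finite cycles;
- if $N_i$ is the period of $\Lambda_i$, then $g^{N_i}|_{\Lambda_i}$ is a Kolmogorov automorphism.

The unions of the cycles are then the ergodic components of $g|_{\Lambda(g)}$.

**Theorem 1 (The Main Theorem).** *Let $\mathcal V$ be a neighborhood of the identity in $\mathrm{Diff}^\infty_m(M)$. There is a Borel probability measure $\mathbb P$, with compact support in $\mathcal V$, that has the following properties.*

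*a) For every $f\in\mathrm{Diff}^2_m(M)$ and $\mathbb P$-almost every $\varphi$, the map $\varphi\circ f$ has a Pesin decomposition.*

*b) If $M$ is symplectic and $m$ is the Liouville measure, then $\mathbb P$ may be chosen to be supported on symplectic diffeomorphisms.*

In particular, maps with a Pesin decomposition are $C^r$-dense among volume preserving maps, and among symplectic maps, for every $2\le r\le\infty$.

**Remark 1.** One measure serves all $f$, as in the notion of prevalence [HSY]. The proof gives a Borel set of maps with a Pesin decomposition that contains $\varphi\circ f$ almost surely. So, by Fubini, any finite-parameter family $f_t$ has an arbitrarily small perturbation $\varphi\circ f_t$ with a Pesin decomposition for Lebesgue almost every $t$.

**Remark 2.** For $d=2$ the theorem follows from [P]. For $d\ge 3$ some notion of typicality is needed, as $A\times\mathrm{id}$ shows. We do not claim that $\Lambda(g)$ has positive measure, that its zero exponents disappear, or that the decomposition is generic in the sense of Baire.

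The theorem may be summarized as follows.

> **For a typical conservative diffeomorphism, almost every orbit either has only zero Lyapunov exponents, or is equidistributed in a set of positive volume on which an iterate of the map has the Kolmogorov property.**

### 1.3 The case of a dominated splitting

Domination makes the chaotic set the whole phase space.

**Theorem 2.** *Let $f\in\mathrm{Diff}^2_m(M)$ have a nontrivial dominated splitting, and let $\mathcal V$ be small enough. Then for $\mathbb P$-almost every $\varphi$, the manifold $M$ is, mod $0$, a union of at most countably many ergodic components of $\varphi\circ f$. Each has positive volume and is Kolmogorov up to a finite period.*

This covers the conservative skew products over Anosov maps that satisfy the domination condition of [IN]. It also covers maps with no uniformly expanding or contracting bundle.

### 1.4 First integrals

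**Theorem 3.** *For $g=\varphi\circ f$ as in Theorem 1, almost surely the following hold.*

*a) Every measurable function $F$ with $F\circ g=F$ takes at most countably many values on $\Lambda(g)$, mod $0$.*

*b) The orbit closure of almost every point of $\Lambda(g)$ has positive volume.*

Thus a typical system has no hidden integral of motion in its chaotic region, even one that is merely measurable.

## 2 The random perturbation

Put
$$\rho_i=e^{-(i!)^2},\qquad \varepsilon_i=\rho_i^{\,i},\qquad i\ge i_0 .$$
For each *level* $i$ choose a maximal $\rho_i/2$-separated subset of $M$. We denote the points of all these sets by $c_k$, with the convention that the index $k$ remembers its level $i$. We write $B_k(t)$ for the closed ball of radius $t\rho_i$ about $c_k$. At each level the balls $B_k(1/2)$ cover $M$. For fixed $t$, the balls $B_k(t)$ of one level have multiplicity bounded independently of the level.

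Fix a finite atlas in which $m$ is the Lebesgue measure. In case b) of Theorem 1 take a Darboux atlas. On $\mathbb R^d$ choose compactly supported divergence free vector fields, Hamiltonian in case b), that equal the coordinate fields on a large ball. Rescale space by $\rho_i$, multiply the fields by $\varepsilon_i$, and take time-one maps of their linear combinations. For each $v$ in the closed unit ball of $\mathbb R^d$ we get a conservative diffeomorphism $\varphi_{k,v}$, called a *kick*, such that:

- on $B_k(3)$ it is the translation by $\varepsilon_iv$ in a chart;
- outside $B_k(C_0-1)$ it is the identity, where $C_0$ is a constant;
- its $C^r$ distance to the identity is $O_r(\varepsilon_i\rho_i^{-r})$.

We call $U_k=B_k(C_0)$ the *zone* of the kick.

The kicks of one level split into a bounded number of families with disjoint supports. Number the indices level by level, and within a level family by family. For a *configuration* $a=(a_k)$ put
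$$\varphi_a=\cdots\circ\varphi_{2,a_2}\circ\varphi_{1,a_1}.$$
Level $i$ contributes $O_r(\rho_i^{\,i-r})$ in the $C^r$ norm. Hence the composition converges in $C^\infty$, depends continuously on $a$, and lies in $\mathcal V$ if $i_0$ is large.

Let the $a_k$ be independent, with a common smooth density supported in the unit ball. The measure $\mathbb P$ is the law of $\varphi_a$.

From now on $f$ is fixed and $g=g_a=\varphi_a\circ f$. The maps $g_a^{\pm1}$ are uniformly bounded in $C^2$. Let $L\geq 2$ be an integer bounding their Lipschitz constants.

**Proposition 1.** *Let $k$ have level $i$, and fix all coordinates except $a_k$.*

*a) If $g(\zeta)\notin U_k$ for one value of $a_k$, then $g$ does not depend on $a_k$ near $\zeta$.*

*b) If $g(\zeta)\in B_k(2)$ for one value of $a_k$, then $g(\zeta)$ moves by $O(\varepsilon_i)$ as $a_k$ varies. Its law has a density with respect to $m$ that is bounded by $O(\varepsilon_i^{-d})$ and has Lipschitz constant $O(\varepsilon_i^{-d-1})$.*

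**Proof.** Write $g=\Psi\circ\varphi_{k,a_k}\circ\Phi$, where $\Psi$ and $\Phi$ do not depend on $a_k$. The map $\Psi$ is $C^2$-close to the identity and moves points by $O(\varepsilon_i)$. In case a), $\Phi(\zeta)$ lies outside the support of the kick. In case b), it lies in $B_k(3)$. $\square$

We will use statement a) in the following way. Fix all kicks except those of finitely many levels. Take a finite orbit segment of a given point, and let $S(a)$ be the set of indices of these levels whose zones meet prescribed neighborhoods of the points of the segment. A configuration that agrees with $a$ on $S(a)$ has the same segment, the same derivatives along it, and the same set $S$. Therefore, *conditioned on $S$ and on the kicks in $S$, the other kicks of these levels are independent and have their original laws.* We call this *freezing* $S$.

## 3 Unstable discs

### 3.1 Admissible points

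We use three standard facts about a map $g\in \mathrm{Diff}^2_m(M)$.

**(F1)** Almost every $x\in\Lambda(g)$ has an immersed unstable manifold $W^u(x)$. It is tangent to the sum $E^u(x)$ of the Oseledets spaces with positive exponents, and is locally the graph of a function with Lipschitz derivative. The size of this graph and the Lipschitz constant are measurable in $x$; see [P], [BP]. All these objects are also Borel in $g$.

**(F2)** There is a measurable partition $\xi$ subordinate to $W^u$ such that the atoms of $g^k\xi$ increase to the whole leaves as $k\to\infty$. The conditional measures of $m$ on these atoms have densities with respect to leaf volume. The ratio of the densities at $x$ and at $x'$ is
$$\Delta(x',x)=\prod_{i\ge1}\frac{\mathrm{Jac}^u g(g^{-i}x')}{\mathrm{Jac}^u g(g^{-i}x)};$$
see [LS] and [LY, §6.1].

**(F3)** Every set in the Pinsker $\sigma$-algebra of $(g,m)$ is, mod $0$, a union of unstable manifolds [LY, Theorem B].

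Fix the following *parameters*: integers $1\le u,s<d$, a rational $\lambda>0$, and an integer $p$ such that $\sigma=e^{\lambda p}\ge4$. There are countably many choices. Put
$$G=g^p,\qquad \kappa=\max(5,\lambda^{-1}\log L),\qquad \eta'=\frac1{100\kappa},\qquad \eta=\frac{\eta'}{1000\,d}.$$
Then $\|DG^{\pm1}\|\le\sigma^\kappa$, and $\eta$ does not depend on $p$. Constants in $O(\cdot)$ and $\lesssim$ may depend on $f$ and on the parameters, but not on the configuration.

Let $\hat G$ be the action of $G$ on the bundle of $u$-planes. For $\hat x=(x,E)$ put $\alpha=\|DG^{-1}|_E\|$. Let $\nu$ be the norm of the map induced by $DG$ from $T_{G^{-1}x}M/DG^{-1}E$ to $T_xM/E$. Fix a Lipschitz function $b(\hat x)\in[0,1]$ of $(\alpha,\nu)$ such that
$$b=0\ \text{ if }\ \alpha\le\sigma^{-6}\text{ and }\nu\le\sigma^{1/2},\qquad b=1\ \text{ if }\ \alpha\ge\sigma^{-5}\text{ or }\nu\ge\sigma .$$
Thus $b$ marks the steps at which hyperbolicity fails.

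For a point $x$ of a $u$-dimensional submanifold, $\hat x$ denotes this point together with the tangent plane. Let $M^+$ be the set of points with exactly $u$ positive exponents. On the unstable manifolds of its points define
$$P(x)=\sup_{q\ge0}\sum_{t=0}^{q-1}\big(b(\hat G^{-t}\hat x)-\eta\big),\qquad Q(x)=\sup_{q\ge0}\sum_{t=0}^{q-1}\big(b(\hat G^{-t}\hat x)-\eta'\big).$$
Note that $0\le Q\le P\le\infty$.

An *$(r,c)$-disc at $x$* is a submanifold which, in the exponential chart at $x$, is the graph of a function $h$ over the $r$-ball of its tangent plane, with $h(0)=0$, $Dh(0)=0$ and $\mathrm{Lip}\,Dh\le c$. The next lemma is a version of the Hadamard–Perron theorem. It is proved in the Appendix.

**Lemma 1.** *There is a constant $C_1$ such that the following holds with $R_K=C_1\sigma^{8\kappa K}$. Let $V$ be a $u$-dimensional manifold containing a $(\sigma^{-2i},\sigma^{i/2})$-disc at $z$. Suppose that the point $x=G^iz$ of $G^iV$ satisfies*
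$$\sum_{t=0}^{q-1}b(\hat G^{-t}\hat x)\le\eta'q+K\qquad\text{for all }q\le i .$$

*a) The manifold $G^iV$ contains an $(R_K^{-1},R_K)$-disc $V_0$ at $x$, of slope at most $1/10$.*

*b) For $w,w'\in V_0$ and $0\le t\le i$,*
$$d(G^{-t}w,G^{-t}w')\le R_K\sigma^{-4t}d(w,w'),\qquad d(\hat G^{-t}\hat w,\hat G^{-t}\hat w')\le R_K\sigma^{-3t}d(w,w').$$

*c) If $T\le i$ and a point $w\in M$ satisfies $d(G^{-t}w,G^{-t}x)\le R_K^{-2}\sigma^{-4t}$ for $0\le t\le T$, then $d(w,V_0)\le\sigma^{-T}$.*

Call $x\in M^+$ *$K$-admissible* if $Q(x)\le K$ and, for arbitrarily large $i$, the leaf $W^u(G^{-i}x)$ contains a $(\sigma^{-2i},\sigma^{i/2})$-disc at $G^{-i}x$. By (F1) and Poincaré recurrence, the second condition holds almost everywhere.

At a $K$-admissible point we get a disc $V_0\subset W^u(x)$ for which b) and c) hold for all $t$ and $T$. By b), the functions $P$, $Q$ and $\log\Delta(x,\cdot)$ are $O(R_K)$-Lipschitz on $V_0$, unless $P$ is identically infinite there. For small $\ell$, let $D_x^\ell$ be the normalized leaf volume on $V_0\cap B(x,\ell)$.

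### 3.2 Decomposition of the volume into discs

We may take $C_1$ as large as we wish.

**Lemma 2.** *Let $4\ell\le R_{K+1}^{-3}$, and let $\tilde m=\int D_x^\ell\,dm(x)$, where the integral is over the $(K+1)$-admissible points. Then $\tilde m\le(1+\ell^{1/2})\,m$ everywhere, and $\tilde m\ge(1-\ell^{1/2})\,m$ on the set $\{Q\le K\}$.*

**Proof.** For every measurable $F\ge0$,
$$\int\!\!\int_{W^u(x)}F(x,x')\,dx'\,dm(x)=\int\!\!\int_{W^u(x')}F(x,x')\,\Delta(x',x)\,dx\,dm(x').$$
Indeed, if $F$ is supported on pairs lying in one atom of $g^k\xi$, this is the Fubini theorem inside the atoms. The general case follows by monotone convergence.

Hence the density of $\tilde m$ at $x'$ is $\int\Delta(x',x)\,v(x)^{-1}dx$. Here $v(x)$ is the volume of the support of $D^\ell_x$, and we integrate over the admissible $x$ for which this support contains $x'$.

On the domain of integration, $\Delta$ and $v(x)/v(x')$ are both $1+O(\ell R_{K+1})$. The domain is contained in the $\ell$-ball about $x'$ in its local leaf. If $Q(x')\le K$, it is the whole ball, mod $0$. Finally, $O(\ell R_{K+1})\le\ell^{1/2}$. $\square$

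**Lemma 3.** *Uniformly in $i\ge1$ and $t>0$,*
$$m\{x\in M^+:\ Q(x)\le2,\ d(x,g^{-i}x)\le t\}\lesssim t .$$

**Proof.** By Lemma 2, it suffices to bound the measure of this set with respect to $D^\ell_x$, for a fixed $\ell$ and a $3$-admissible $x$. By Lemma 1 b), there is a constant $i_1$ such that $g^{-i}$ is $\frac12$-Lipschitz on the disc for all $i\ge i_1$. For such $i$, the points of the disc with $d(w,g^{-i}w)\le t$ form a set of diameter at most $4t$. For $i<i_1$, the inequality $d(w,g^{-i}w)\le t$ implies $d(w,g^{-ii_1}w)\lesssim t$, and the previous case applies. $\square$

Everything in this section applies equally to $g^{-1}$, with $s$ in place of $u$. This gives a set $M^-$, a function $Q^-$, the notion of an *$s$-admissible* point with a given constant $K$, and measures $W_y^\ell$ on stable discs.

We will also use the following form of the Pliss lemma, which is proved by covering the indices greedily with disjoint blocks.

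> $(*)$ Let $b_1,\dots,b_q\ge0$. The number of indices at which some block of consecutive terms with mean greater than $\eta'$ starts is at most $\sum b_t/\eta'$. The same holds for the indices at which such a block ends.

## 4 Correlations between stable and unstable discs

### 4.1 The main estimate

Throughout this section $j$ is a large integer. Kicks of level $j-1$ are called *coarse*, and kicks of level $j$ are called *fine*. Put
$$\rho=\rho_{j-1},\quad n=\log(1/\rho_{j+3}),\quad N=pn+1,\quad T=n^2,\quad K=\eta n+1,\quad \ell=\sigma^{-n/(10d)},\quad R=R_{K+1}.$$
For large $j$,
$$\rho_j=\rho^{\,j^2},\qquad T\le(\log 1/\rho)^3,\qquad R\le\sigma^{n/(1000d)},\qquad 4\ell\le R^{-3},\qquad \ell^{1/2}\le\rho_j . \tag{1}$$

**The kernel.** Let $\psi_j(y,z)$ be the function $(\rho_{j+1}-d(y,z))_+$, normalized so that $\int\psi_j(y,z)\,dm(z)=1$. Put $\chi=\psi_{j+1}-\psi_j$. This kernel vanishes for $d(y,z)>\rho_{j+1}$, and
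$$\int\chi\,dm(z)=0,\qquad \int|\chi|\,dm(z)\le2,\qquad \int|\chi|\,dm(y)\lesssim1,\qquad |\chi|\lesssim\rho_{j+2}^{-d}. \tag{2}$$

We need two cutoff functions. Both depend only on the orbit segment $z,gz,\dots,g^{pn}z$ and on the derivatives along it.

**The hyperbolicity cutoff.** Put $\beta_q(\hat z)=\sum_{t=0}^{q-1}\big(b(\hat G^{n-t}\hat z)-\eta\big)$. For $\pi\ge0$ define
$$\Theta_\pi(\hat z)=\big(1-\max\{\beta_0,\dots,\beta_n,\ \beta_n+\pi\}\big)_+ .$$
This function is $1$-Lipschitz in $\pi$. It is positive only if $\pi\le K$ and $\sum_{t=1}^nb(\hat G^t\hat z)\le K$. On unstable manifolds,
$$\big(1-P(G^nz)\big)_+=\Theta_{P(z)}(\hat z). \tag{3}$$
So the remote past enters the left-hand side only through the single number $P(z)$. This is what will allow us to work without any rate of return to the set $\{P<1\}$.

**The isolation cutoff.** For $0\le t\le pn$, let $d_t$ be the distance from $g^tz$ to the other points $g^{t'}z$, $0\le t'\le pn$, $t'\ne t$. Let $d_*$ be the largest number such that $d_{pn}\ge d_*$, and $d_t\ge d_*$ for at least $0.9\,pn$ values of $t$. Put
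$$\iota(z)=\min\big(1,\ (\rho^{-2/3}d_*-1)_+\big).$$
Then $\iota>0$ implies $d_*>\rho^{2/3}$, and $d_*\ge2\rho^{2/3}$ implies $\iota=1$.

**The correlation.** For a measure $D$ on a $u$-dimensional disc and a measure $W$ on $M$, define
$$I_\pi(D,W)=\iint Y(y,z)\,dW(y)\,dD(z),\qquad Y(y,z)=\chi(y,g^Nz)\,\Theta_\pi(\hat z)\,\iota(z).$$

Call $y$ *non-recurrent* if $d(y,g^iy)>\rho^{1/2}$ for $1\le i\le pT$. Let $\Pi=\rho\mathbb Z\cap[0,K+2]$, and put
$$E_j(g)=\sum_{\pi\in\Pi}\iint\big|I_\pi(D_x^\ell,W_y^\rho)\big|\,dm(x)\,dm(y).$$
Here $x$ runs over the $(K+1)$-admissible points, and $y$ runs over the non-recurrent points that are $s$-admissible with constant $2$.

**Proposition 2.** *For large $j$ we have $\mathbb E\,E_j\le\rho_{j-1}$. Consequently, almost surely $\sum_jE_j(g)<\infty$ for every choice of the parameters.*

We first estimate $I_\pi$ for discs that do not depend on the configuration. In Subsections 4.2 and 4.3 the following objects are fixed:

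- a number $\pi\in\Pi$;
- an $(R^{-1},R)$-disc $V$ of dimension $u$, and the normalized volume $D$ on its part within distance $\ell$ of the center;
- an $(R_2^{-1},R_2)$-disc of dimension $s$, and the normalized volume $W$ on its part within distance $\rho$ of the center.

### 4.2 Coarse kicks

The first lemma is deterministic. It says that very few hyperbolic orbits can spend most of their time in a small number of balls.

**Lemma 4.** *Let $Z$ be a union of $O(T)$ balls of radius $O(\rho)$. For every configuration, the set of $z$ such that $\Theta_\pi(\hat z)>0$ and $G^iz\in Z$ for at least $0.8n$ values of $i\in[1,n]$ has $D$-measure at most $\sigma^{-n/10}$.*

**Proof.** Call a time $i\in[n/10,n]$ *regular* for $z$ if $\sum_{t=0}^{q-1}b(\hat G^{i-t}\hat z)\le\eta'q$ for all $q\le i$. By (1), for such $i$ the disc $V$ contains a $(\sigma^{-2i},\sigma^{i/2})$-disc at $z$. So Lemma 1 applies with $K=0$. Around $G^iz$, the manifold $G^iV$ contains a disc of fixed size on which $G^{-i}$ has bounded distortion of volume. Let $r>0$ be a constant such that this disc contains the intrinsic ball of radius $r$.

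If $\Theta_\pi(\hat z)>0$, then by $(*)$ at most $K/\eta'\le n/100$ times in $[n/10,n]$ fail to be regular. So a point $z$ as in the statement has at least $n/2$ regular times with $G^iz\in Z$. Put $h=\lceil\log_\sigma(1/\rho)\rceil$ and $J=\lceil n/(2h)\rceil$. Among these times we can select $i_1<\dots<i_J$ with gaps at least $h$.

Fix such a sequence, and let $Z'$ be the set of all $z$ for which it can be selected. Let $V_t\subset V$ be the $G^{i_t}$-preimage of the intrinsic $r/4$-neighborhood of $G^{i_t}Z'$ in $G^{i_t}V$. We claim that
$$\mathrm{vol}\,V_{t+1}\lesssim T\rho\cdot\mathrm{vol}\,V_t .$$

By Lemma 1 b), the set $G^{i_t}V_{t+1}$ lies within intrinsic distance $\rho$ of $G^{i_t}Z'$, and hence within distance $\rho$ of $Z$. Take a maximal $r/2$-separated subset of $G^{i_t}Z'$ in the intrinsic metric. The balls of radius $r/4$ about its points are disjoint and lie in $G^{i_t}V_t$. The balls of radius $r$ about these points cover $G^{i_t}V_{t+1}$. In each of them, the $\rho$-neighborhood of $Z$ has volume $O(T\rho)$. The claim follows by bounded distortion.

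Since $Z'\subset V_J$, and there are at most $n^J$ sequences, the measure in question is at most
$$C\ell^{-u}\,n^J(CT\rho)^{J-1}\le C\sigma^{n/10}\rho^{-1}\rho^{0.9J}\le\sigma^{-n/10}.$$
In the last step we used $\rho^J\le\sigma^{-n/4}$. $\square$

**Lemma 5.** *Fix all kicks except the coarse ones outside a set $\Sigma$ of $O(T)$ indices. Then for every $y\in M$,*
$$\mathbb E\int|Y(y,z)|\,dD(z)\le H:=\rho^{-dj}.$$

**Proof.** Consider a coarse index $k\notin\Sigma$ and a time $1\le t\le N$. Call the pair $(k,t)$ *private* for $z$ if $g^tz\in B_k(1)$ and $g^{t'}z\notin U_k$ for all other $t'\in[1,N]$.

Fix $z$, $k$, $t$ and all kicks except $a_k$. Let $g_0$ be the map with $a_k=0$. If the pair is private, then by Proposition 1,
$$g^{t'}z=g_0^{t'}z\notin U_k\ \ (1\le t'<t),\qquad g_0^tz\in B_k(2),\qquad g^Nz=g_0^{N-t}(g^tz).$$
The first two conditions do not involve $a_k$. When they hold, $g^tz\in B_k(3)$ for every $a_k$, and the law of $g^tz$ has density $O(\varepsilon_{j-1}^{-d})$. The map $g_0^{N-t}$ preserves $m$, so by (2)
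$$\mathbb E\Big[\,|\chi(y,g^Nz)|\cdot 1_{(k,t)\text{ is private}}\Big]\lesssim\varepsilon_{j-1}^{-d}\ \mathbb P\big(g^tz\in B_k(3)\big).$$
Sum over $k$ and $t$. The points with a private pair contribute $O(N\varepsilon_{j-1}^{-d})$, which is at most $H/2$.

Now suppose that $z$ has no private pair and $Y(y,z)\ne0$. Since $\iota(z)>0$, at least $0.9pn-1$ times $t\in[1,pn]$ satisfy $d_t>\rho^{2/3}$. The last point $g^Nz$ is within $2C_0\rho$ of at most one of the corresponding points $g^tz$. Each of the others lies in a coarse ball $B_k(1)$, and necessarily $k\in\Sigma$, since otherwise $(k,t)$ would be private.

Hence, for at least $0.8n$ values of $i$, the point $G^iz$ is within $L^p\rho$ of one of the points $g^qc_k$ with $k\in\Sigma$ and $0\le q<p$. By Lemma 4 and (2), such $z$ contribute $O(\sigma^{-n/10}\rho_{j+2}^{-d})$. This is at most $1$, because $\sigma^{-n}\le\rho_{j+3}$. $\square$

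### 4.3 Fine kicks

**Lemma 6.** *Fix all kicks except the coarse and fine ones outside a set $S$. Suppose that $S$ contains $O(T)$ coarse indices, and that only $O(T)$ of its fine indices have zones meeting the support of $W$. Then*
$$\mathbb E\,I_\pi(D,W)^2\le\rho_j^{1/2}.$$

**Proof.** For each $y$ choose measurably a fine index $k(y)$ with $y\in B_{k(y)}(1/2)$. We first show that, if $k=k(y)\notin S$ and we average over $a_k$ alone, then
$$\big|\mathbb E_{a_k}Y(y,z)\big|\le\rho_j\qquad\text{for every }z. \tag{4}$$

Whether one of the points $g^tz$, $1\le t\le pn$, lies in $U_k$ does not depend on $a_k$.

Suppose that one of them does, and that $\chi(y,g^Nz)\ne0$. Then $g^tz$ and $g^Nz$ both lie in $U_k$. So $d(g^{t-1}z,g^{pn}z)=O(\rho_j)$, and $\iota(z)=0$. Thus $Y(y,z)=0$ for every value of $a_k$.

Suppose that none of them does. Then both cutoffs and the point $\zeta=g^{pn}z$ are independent of $a_k$. If $\chi(y,g\zeta)$ is nonzero for some value of $a_k$, then Proposition 1 b) applies to $\zeta$. Since $\chi(y,\cdot)$ has mean zero and is supported in a ball of radius $\rho_{j+1}$,
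$$\big|\mathbb E_{a_k}\chi(y,g\zeta)\big|\lesssim\rho_{j+1}\,\varepsilon_j^{-d-1}=\rho_j^{(j+1)^2-j(d+1)}.$$
This proves (4).

Now write $I_\pi^2$ as the integral of $Y(y,z)Y(y',z')$ over the four variables. Call $y$ *obstructed* for $z'$ if $k(y)\in S$, or if $U_{k(y)}$ contains one of the points $g^tz'$, $1\le t\le N$.

*Unobstructed points.* The event that $y$ is not obstructed does not depend on $a_{k(y)}$. On this event, $Y(y',z')$ does not depend on $a_{k(y)}$ either. Average over $a_{k(y)}$ using (4), and then apply Lemma 5 to $Y(y',z')$. The contribution is at most $\rho_jH$.

*Obstructed points.* Fix $y'$, $z'$ and all the fine kicks. Freeze the $O(T)$ coarse kicks whose zones meet the points $g^tz'$, $1\le t\le N$. This determines $Y(y',z')$ and the set of obstructed points. That set meets the support of $W$ inside $O(T)$ balls of radius $O(\rho_j)$, so its $W$-measure is $O(T\rho_j/\rho)$. For each such $y$, Lemma 5 bounds the conditional expectation of $\int|Y(y,z)|\,dD(z)$ by $H$. A second application of Lemma 5, to $Y(y',z')$, shows that the contribution is $O(H^2T\rho_j/\rho)$.

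Since $H=\rho^{-dj}$ and $\rho_j=\rho^{\,j^2}$, the sum of the two contributions is at most $\rho_j^{1/2}$. $\square$

### 4.4 Freezing the discs

The true discs depend on all the kicks. However, up to a negligible error they are determined by the kicks near a short orbit segment. The next lemma is proved in the Appendix.

**Lemma 7.** *Let $x$ be $K'$-admissible for two maps $g$ and $g_*$ of our family, where $K'\le K+1$. Let $\sigma^{-n}\le\ell'\le R_{K'}^{-3}/4$. Suppose that $g^{-i}=g_*^{-i}$, for $0\le i\le pT$, on the part of the unstable disc of $g_*$ within distance $2\ell'$ of $x$. Then for every Lipschitz function $F$ on the bundle of $u$-planes, the integrals of $F(\hat z)$ against the measures $D_x^{\ell'}$ of the two maps differ by at most $\sigma^{-T/5}\|F\|_{\mathrm{Lip}}$.*

Here $\|F\|_{\rm Lip}$ includes the supremum norm. The same lemma holds for stable discs.

**Proof of Proposition 2.** Fix $x$, $y$ and $\pi$. Let $\mathcal A$ be the event that $x$ and $y$ belong to the domains of integration in the definition of $E_j$.

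Fix all kicks that are neither coarse nor fine. Then freeze the set $S$ of coarse and fine kicks whose zones meet one of the balls
$$B(g^{-i}x,\rho_j),\quad 0\le i\le pT,\qquad\text{or}\qquad B(g^iy,\ 2L^pR_2\,\rho),\quad 1\le i\le pT .$$
The set $S$ contains $O(T)$ coarse indices.

If no configuration with these frozen data belongs to $\mathcal A$, the conditional contribution is zero. Otherwise choose one that does, and let $D$ and $W$ be its measures $D_x^\ell$ and $W^\rho_y$. Since $y$ is non-recurrent, the fine zones frozen on account of $y$ do not meet the support of $W$. Only $O(T)$ fine zones are frozen on account of $x$. So Lemma 6 applies to $D$ and $W$.

Take any other configuration in $\mathcal A$ with the same frozen data. By Lemma 1 b) and (1), the first $pT$ backward images of the doubled disc of $D$ stay in the balls listed above. The same is true of the forward images of the doubled disc of $W$. So the hypotheses of Lemma 7 hold for both discs.

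As a function of $(y,\hat z)$, the integrand $Y$ has Lipschitz norm $e^{O(n)}$. Since $T=n^2$, on $\mathcal A$ we have
$$\big|I_\pi(D_x^\ell,W_y^\rho)-I_\pi(D,W)\big|\le e^{O(n)}\sigma^{-T/5}\le\rho_j .$$
By Lemma 6,
$$\mathbb E\big[1_{\mathcal A}\,|I_\pi(D_x^\ell,W_y^\rho)|\big]\le2\rho_j^{1/4}.$$
Integrate over $x$ and $y$, and sum over the $O(n/\rho)$ values of $\pi$. The result is at most $\rho$. $\square$

## 5 Pesin's decomposition regained

### 5.1 Reduction to the Pinsker algebra

Fix a map $g=g_a$ for which $\sum_jE_j(g)<\infty$ for every choice of the parameters. By Proposition 2, almost every configuration gives such a map. Let $\mathcal P$ be the Pinsker $\sigma$-algebra of $(g,m)$. It contains all invariant sets, and it is the same for all nonzero powers of $g$.

It suffices to prove that $\mathcal P$ is purely atomic on $\Lambda(g)$. Indeed, $g$ permutes the atoms and preserves their measures, so every atom is periodic. The return map to an atom has trivial Pinsker algebra, that is, it is a Kolmogorov automorphism.

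Suppose that the non-atomic part of $\mathcal P$ in $\Lambda(g)$ has positive measure. This part is invariant. It therefore contains an invariant set $X$ of positive measure with the following properties:

- the numbers $u$ and $s$ of positive and negative exponents are constant on $X$;
- all nonzero exponents on $X$ are at least $7\lambda$ in absolute value, for some rational $\lambda>0$.

Since the exponents add up to zero, $u,s\ge1$.

The exponents on $TM/E^u$ are nonpositive. So, by the Oseledets theorem, $\int_Xb\,dm\to0$ as $p\to\infty$. The maximal ergodic inequality gives
$$m\{x\in X:P(x)>0\}\le\eta^{-1}\int_Xb\,dm,$$
and $\eta$ does not depend on $p$. Fix $p$ so large that $P=0$ on nine tenths of $X$, and likewise $Q^-=0$ on nine tenths of $X$. All the parameters are now fixed.

Put $\theta^+=(1-P)_+$ on $M^+$ and $\theta^-=(1-Q^-)_+$ on $M^-$, and extend both functions by zero.

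Given $\tau>0$, split $X$ into finitely many sets of $\mathcal P$, each of measure less than $\tau$. Let $\Omega(y,z)=1$ if $y$ and $z$ lie in the same set of this partition, and $\Omega(y,z)=0$ otherwise. Define
$$\mathcal B_j=\iint\Omega(y,z)\,\theta^-(y)\,\theta^+(g^{-1}z)\,\psi_j(y,z)\,dm(y)\,dm(z).$$
The kernels $\psi_j$ form an approximate identity, so
$$\lim_{j\to\infty}\mathcal B_j=\int_X\theta^-\cdot(\theta^+\circ g^{-1})\,dm\ \ge\ 0.8\,m(X). \tag{5}$$
On the other hand,
$$\mathcal B_j\lesssim\tau\rho_{j+1}^{-d}. \tag{6}$$
We will show that $\mathcal B_j$ cannot grow enough to satisfy both.

### 5.2 Passing from one scale to the next

**Proposition 3.** *For large $j$,*
$$|\mathcal B_{j+1}-\mathcal B_j|\le E_j(g)+O(\rho_{j-1}^{1/4}),$$
*uniformly in $\tau$ and in the partition.*

**Proof.** We use the notation of Section 4. Since $m$ is invariant and $g^N=g\circ G^n$,
$$\mathcal B_{j+1}-\mathcal B_j=\iint\Omega(y',g^Nz)\,\theta^-(y')\,\theta^+(G^nz)\,\chi(y',g^Nz)\,dm(y')\,dm(z).$$
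We make four modifications of this integral. By (2), each of them changes it by $O(\rho^{1/4})$.

*Step 1. Insert the factor $\iota(z)$.* Let $\mathcal R$ be the set of points $x$ with $Q(x)\le2$ and $d(x,g^{-i}x)\le\rho^{1/2}$ for some $1\le i\le pT$. By Lemma 3, the points $z$ such that $G^iz\in\mathcal R$ for some $0\le i\le n$ have measure $O(nT\rho^{1/2})$. It suffices to show that $\iota(z)=1$ for every other $z$ with $P(G^nz)<1$.

Put $b_t=b(\hat G^{n-t}\hat z)$ for $t\ge0$. The sum of the first $q$ terms is at most $\eta q+1$, for every $q$. Suppose that $Q(G^{n-t}z)>1$ for some $t\le n$. Then a block of some length $q$ starting at $t$ has sum greater than $\eta'q+1$. This forces $(\eta'-\eta)q<\eta t$, and so $q\le n$. By $(*)$, applied to $b_0,\dots,b_{2n}$, this happens for at most $n/100$ values of $t$. It does not happen for $t=0$.

Call a time $t\in[0,pn]$ *good* if $Q(G^{\lfloor t/p\rfloor}z)\le1$. The time $pn$ is good, and at most $pn/100$ times are not. If $t$ is good and $0\le t'<t$, then, since $G^{\lfloor t/p\rfloor}z\notin\mathcal R$,
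$$d(g^tz,g^{t'}z)>L^{-p}\rho^{1/2}>4\rho^{2/3}.$$
In particular, the points at good times are pairwise more than $4\rho^{2/3}$ apart. Each of the remaining points is therefore within $2\rho^{2/3}$ of at most one of them. So $d_t\ge2\rho^{2/3}$ for $t=pn$ and for at least $0.98\,pn$ values of $t$. Hence $\iota(z)=1$.

*Step 2. Decompose into discs.* By (3), the integrand vanishes unless $Q(z)\le P(z)\le K$. It also vanishes unless $Q^-(y')\le1$. By Lemma 2, we may replace $dm(z)$ by $\int D_x^\ell\,dm(x)$, taken over the $(K+1)$-admissible $x$. Likewise we may replace $dm(y')$ by $\int W_y^\rho\,dm(y)$, taken over the points $y$ that are $s$-admissible with constant $2$. The error is $O(\ell^{1/2}+\rho^{1/2})$, and both new measures are at most $2m$.

*Step 3. Discard the recurrent centers $y$.* By Lemma 3 for $g^{-1}$, they have measure $O(T\rho^{1/2})$.

*Step 4. Make the weights local.* Replace $\theta^-(y')$ by $\theta^-(y)$, which differs from it by $O(\rho)$. On the support of $D^\ell_x$ the function $P$ varies by less than $\rho$. If $P(x)>K+1$, this disc contributes nothing. Otherwise choose $\pi(x)\in\Pi$ within $\rho$ of $P(x)$. Using (3), replace $\theta^+(G^nz)$ by $\Theta_{\pi(x)}(\hat z)$, which differs from it by at most $2\rho$.

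Now apply (F3) to $g$ and to $g^{-1}$. For almost all $x$ and $y$, the function $\Omega(y',g^Nz)$ is constant for $W_y^\rho\times D_x^\ell$-almost all $(y',z)$. The modified integral thus has the form
$$\iint c(x,y)\,I_{\pi(x)}(D_x^\ell,W_y^\rho)\,dm(x)\,dm(y),\qquad 0\le c\le1 .$$
Its absolute value is at most $E_j(g)$. $\square$

### 5.3 Proofs of the theorems

**Proof of Theorem 1.** The bounds in Proposition 3 are summable and do not depend on the partition. So there is $j_0$ such that
$$\sum_{j\ge j_0}|\mathcal B_{j+1}-\mathcal B_j|<0.1\,m(X)$$
for every partition. By (6), we can then choose $\tau$ so small that $\mathcal B_{j_0}<0.1\,m(X)$. This contradicts (5). Hence $\mathcal P$ is purely atomic on $\Lambda(g)$, and statement a) is proved.

For statement b), use the Hamiltonian kicks of Section 2. The argument is unchanged. $\square$

**Proof of Theorem 2.** A dominated splitting persists under $C^1$-small perturbations. At a Lyapunov regular point, it forces the largest exponent to exceed the smallest one. The exponents add up to zero, so the largest is positive. Thus $\Lambda(g)=M$ mod $0$, and Theorem 1 applies. $\square$

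**Proof of Theorem 3.** An invariant function is constant almost everywhere on each ergodic component, which gives a). Almost every orbit in a component is dense in the support of the restriction of $m$ to that component, which gives b). $\square$

## 6 Appendix

### 6.1 The graph transform: proof of Lemma 1

Write $\hat G^{-t}\hat x=(x_t,E_t)$. Use exponential charts at the points $x_t$, with coordinates $(\xi,\omega)\in E_t\oplus E_t^\perp$. In these charts, $G$ becomes a map $F_t=(F^1_t,F^2_t)$ from chart $t$ to chart $t-1$. It fixes the origin, has uniformly bounded second derivatives, and
$$DF_t(0)=\begin{pmatrix}A_t&B_t\\0&N_t\end{pmatrix}.$$

Put $b_t=b(x_{t-1},E_{t-1})$. Considering the cases $b_t<1$ and $b_t=1$ separately, and using $\kappa\ge5$, we get
$$\|A_t^{-1}\|\le\sigma^{-5+2\kappa b_t},\qquad\|N_t\|\le\sigma^{1+\kappa b_t}.$$
By hypothesis,
$$e_t:=\kappa(b_1+\dots+b_t)\le t/100+\kappa K .$$

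For a large constant $C_2$ and a small constant $\tau_0$, put
$$c_t=C_2\,\sigma^{6\kappa K+t-6e_t},\qquad r_t=\tau_0C_2^{-1}\sigma^{-6\kappa K-3t+2e_t}.$$
Then
$$C_2\sigma^{t/2}\le c_t\le c_0\sigma^t,\qquad r_0\sigma^{-3t}\le r_t\le\sigma^{-2t},\qquad r_t\le r_tc_t\le\tau_0 .$$
In particular, $V$ contains an $(r_i,c_i)$-disc at $x_i=z$.

We claim that the image of an $(r_t,c_t)$-disc at $x_t$, given by a function $h_t$, contains an $(r_{t-1},c_{t-1})$-disc at $x_{t-1}$.

The slope of $h_t$ is at most $\tau_0$. So the derivative of $\xi\mapsto F_t^1(\xi,h_t(\xi))$ differs from $A_t$ by $O(\tau_0)$. For small $\tau_0$ this map is injective, and its inverse is $2\|A_t^{-1}\|$-Lipschitz. Its image contains the ball of radius $r_t/(2\|A_t^{-1}\|)\ge r_{t-1}$. Over this ball the image of the disc is the graph of a function $h_{t-1}$, of slope $O(\tau_0)$.

Differentiate the identity $h_{t-1}\big(F^1_t(\xi,h_t(\xi))\big)=F_t^2(\xi,h_t(\xi))$ twice, which is possible almost everywhere. We obtain
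$$\mathrm{Lip}\,Dh_{t-1}\le4\|A_t^{-1}\|^2\big((\|N_t\|+1)\,c_t+O(1)\big)\le8\sigma^{-8}c_{t-1}+O(1)\le c_{t-1},$$
provided that $C_2$ is large. This proves the claim, and statement a) follows.

On these graphs, $G^{-t}$ multiplies distances in the coordinate $\xi$ by at most
$$2^t\sigma^{-5t+2e_t}\le\sigma^{2\kappa K-4t}.$$
The tangent plane to the graph of $h_t$ is $O(c_0\sigma^t)$-Lipschitz in $\xi$. These two estimates give b), for $C_1$ large.

For c), write $G^{-t}w=(\xi_t,\omega_t)$ in chart $t$, and put $v_t=|\omega_t-h_t(\xi_t)|$. For $C_1$ large, the points $G^{-t}w$ lie deep inside the domains of the graphs. Compare the images under $F_t$ of $(\xi_t,\omega_t)$ and of $(\xi_t,h_t(\xi_t))$. The second image lies on the graph of $h_{t-1}$, whose slope is at most $\tau_0$. Therefore
$$v_{t-1}\le(\|N_t\|+O(\tau_0))\,v_t\le2\sigma^{1+\kappa b_t}v_t .$$
Since $v_T\le2R_K^{-2}\sigma^{-4T}$, we get
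$$v_0\le\sigma^{2T+\kappa K}v_T\le\tfrac12\sigma^{-T}.$$
This proves c). $\square$

### 6.2 Locality of the discs: proof of Lemma 7

Let $V_0$ and $V_*$ be the unstable discs at $x$ of $g$ and of $g_*$. Take $w\in V_*$ within distance $2\ell'$ of $x$. The first $pT$ backward iterates of $w$, and those of $x$, are the same for both maps. By Lemma 1 b) for $g_*$,
$$d(G^{-t}w,G^{-t}x)\le2\ell'R_{K'}\sigma^{-4t}\le R_{K'}^{-2}\sigma^{-4t},\qquad 0\le t\le T .$$
By Lemma 1 c) for $g$, it follows that $d(w,V_0)\le\sigma^{-T}$.

Let $V_0$ be the graph of $h$ in the chart at $x$. Consider the function $\omega-h(\xi)$ restricted to $V_*$. Within distance $2\ell'$ of $x$ it is $O(\sigma^{-T})$, and its derivative has Lipschitz constant $O(R)$. By interpolation, within distance $3\ell'/2$ of $x$ its derivative is
$$O\big((R\sigma^{-T})^{1/2}+\sigma^{-T}/\ell'\big)=O(\sigma^{-T/3}).$$

So the projection of this part of $V_*$ to $V_0$ along the $\omega$-direction has the following properties. It fixes $x$, moves points and tangent planes by $O(\sigma^{-T/3})$, and distorts distances by a factor $1+O(\sigma^{-T/3})$. It therefore carries the measure $D^{\ell'}_x$ of $g_*$ to a measure that is within $O(\sigma^{-T/3})$, in total variation, of the measure $D^{\ell'}_x$ of $g$. The lemma follows for large $j$. $\square$
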